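\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\ep}{\varepsilon}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Err}{\mathcal{E}}
\newcommand{\Sing}{\mathfrak{S}}
\newcommand{\HC}{\operatorname{HC}}
\newcommand{\NL}{\operatorname{NL}}
\newcommand{\Ell}{\operatorname{Ell}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Orth}{\operatorname{O}}
\newcommand{\pr}{\operatorname{pr}}

\title{Degrees of Hodge Loci with an Optimal Error Term}
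\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a polarized integral variation of Hodge structure of rank $m\ge 6$ on a quasi-projective variety, we show that the locus of Hodge classes of self-intersection $n$ has degree $\kappa\,\Sing(n)n^{m/2-1}+O(n^{(m-3)/2+\ep})$, where $\kappa$ is explicit and $\Sing(n)$ is the singular series. The exponent $(m-3)/2$ is best possible. When the monodromy is Zariski dense we obtain the corresponding formula for the reduced Hodge locus, which answers a question of Urbanik. We also halve the exponent $2\dim O$ in his upper bound for the Hodge loci attached to an arbitrary orbit $O$. We give applications to surfaces in $\mathbb{P}^3$ and to Jacobians with an elliptic factor.
\end{abstract}

\tableofcontents

\subsection*{Preamble}

Varieties are complex. Variations of Hodge structure are integral, torsion-free, polarized and Tate-twisted to weight zero. The polarization $Q$ is positive on Hodge vectors, and $Q(v)$ means $Q(v,v)$. Definability refers to $\R_{\mathrm{an,exp}}$. Implied constants may depend on the variation, on the projective embedding and on $\ep$, but never on the large integers $n$ and $\nu$. The value of $\ep>0$ may change from line to line.

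\section{Introduction}

Let $\VV$ be a variation of Hodge structure of rank $m$ on a smooth connected quasi-projective variety $S\subset\mathbb{P}^N$. Write $Z_n\subset S$ for the reduced locus where $\VV$ has a primitive integral Hodge vector with $Q(v)=n$. It is algebraic by \cite{CDK}, and Urbanik \cite{U1} asked how $\deg Z_n$ grows with $n$.

The main theorems of \cite{U1} bound the degree of a Hodge locus from above by a count of lattice points in Siegel set orbits, and from below by a count in a bounded open set. The resulting exponents do not match. For general $n$ the upper bound has exponent about $m^2$, and for $n=u\nu^2$ with $u$ fixed the two bounds differ by a power of $\nu$. We prove an asymptotic formula which holds for each individual $n$, and we determine the optimal exponent in its error term.

\subsection{Applications}

For a quadratic lattice $(L,Q)$ of rank $m$ put
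\[ \Sing(n)=\prod_p\lim_{e\to\infty}p^{-e(m-1)}\#\{v\in L/p^eL : Q(v)\equiv n \bmod p^e\}. \]
Define $\Sing^*(n)$ in the same way, counting only vectors $v\notin pL$.

\subsubsection{Noether-Lefschetz Loci}

Let $S=U_d\subset\mathbb{P}^N$ parameterize smooth surfaces of degree $d\ge4$ in $\mathbb{P}^3$, and let $\VV$ be their primitive cohomology, polarized by minus the cup product. Here $m=d^3-4d^2+6d-3$. For square-free $u$, the locus $\NL_{\nu,u}$ of \cite{U1} is $\bigcup_{\nu'|\nu}Z_{u\nu'^2}$.

\begin{thm}\label{surfaces}
There is a constant $c_d>0$ such that
\[ \deg Z_n=c_d\,\Sing^*(n)\,n^{m/2-1}+O(n^{(m-3)/2+\ep}) \]
and, for fixed $u$,
\[ \deg\NL_{\nu,u}=c_d\,u^{m/2-1}\,\Sing(u\nu^2)\,\nu^{m-2}+O(\nu^{m-3+\ep}). \]
For even $n$ we have $\Sing(n)\asymp\Sing^*(n)\asymp1$. For odd $n$ the locus $Z_n$ is empty.
\end{thm}

The bounds for $\deg \NL_{\nu,u}$ in \cite[Thms. 1.3, 1.7]{U1} are $\nu^{m+2h^{2,0}-2}$ from above and, for odd $\nu$, $\nu^{m-2}$ from below. Since the lattice is even, that lower bound should be read with $u$ even.

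\subsubsection{Split Jacobians}

Let $g\ge3$ and fix a projective embedding of the moduli space of genus $g$ curves with level three structure. Let $\Ell_n$ be the reduced locus of curves whose Jacobian contains an elliptic curve $B$ with $B\cdot\Theta=n$.

\begin{thm}\label{jacobians}
There is a constant $c>0$ such that
\[ \deg\Ell_n=c\,n^{2g-1}\prod_{p|n}(1-p^{2-2g})+O(n^{2g-3/2+\ep}). \]
\end{thm}

The upper bound for elliptic factors in \cite[Thm. 1.10, \S6.3]{U1} has exponent $8(g-1)$.

\subsection{The General Case}

\subsubsection{Setup}

Let $(L,Q)$ be a fibre of $\VV$, let $F^\bullet$ be the Hodge filtration, and put $h=\operatorname{rk}F^1$, so that $m=h^{0,0}+2h$. To exclude trivial cases we assume $h\ge1$ and $h^{0,0}\ge1$. The condition $F^2=0$ says that $\VV$ is a twist of an effective variation of weight two.

Let $\HC_n$ be the reduced variety of pairs $(s,v)$, where $v\in\VV_s$ is a Hodge vector with $Q(v)=n$. It is finite over $S$ by \cite{CDK}, and we write $Z'_n$ for its image. The degree of an irreducible variety finite over $S$ is the degree of the closure of its image, multiplied by the degree of the map onto that image. For a reducible variety we sum over all components, whatever their dimension.

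If $F^2=0$ and $\dim S\ge h$, put
\begin{equation}\label{kappa}
\kappa=\frac{\pi^{m/2}}{\Gamma(m/2)\,|\det L|^{1/2}}\int_S c_h(F^1)\wedge\omega^{\dim S-h},
\end{equation}
where $c_h(F^1)$ is the top Chern form of the Hodge metric and $\omega$ is the Fubini-Study form. In all other cases put $\kappa=0$.

\subsubsection{Main Results}

\begin{thm}[\textbf{Hodge Classes}]\label{main}
For every variation of rank $m\ge6$,
\[ \deg\HC_n=\kappa\,\Sing(n)\,n^{m/2-1}+O(n^{(m-3)/2+\ep}). \]
\end{thm}

Nothing is assumed about the weight, the monodromy, the degenerations or the dimensions of the components.

\begin{thm}[\textbf{Hodge Loci}]\label{reduced}
Suppose that $m\ge6$ and that the Zariski closure of the monodromy group contains $\SO(L_\Q)$. Then
\[ \deg Z_n=\tfrac12\kappa\,\Sing^*(n)\,n^{m/2-1}+O(n^{(m-3)/2+\ep}), \]
and the same holds for $Z'_n$ with $\Sing$ in place of $\Sing^*$. Moreover $\kappa>0$ if and only if $F^2=0$ and the period image has dimension at least $h$.
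\end{thm}

This includes period dimension exactly $h$, which the ``strongly $\VV$-likely'' hypothesis of \cite[Thms. 1.6, 1.23]{U1} excludes.

\begin{prop}[\textbf{Optimality}]\label{sharp}
For every $h\ge1$ and $m\ge\max(3h,6)$ there is a variation with these invariants and $\kappa>0$ for which the error in Theorem \ref{main} is not $o(n^{(m-3)/2})$.
\end{prop}

Our last result concerns arbitrary Hodge data. Let $\mathbf{G}\subset\Orth(L_\Q)$ be a $\Q$-group containing the monodromy group and the generic special Mumford-Tate group, and let $O$ be the $\mathbf{G}$-orbit of a rational vector with $Q(v)>0$. Let $\NL_{O,\nu}\subset S$ be the locus where some vector of $O\cap\frac1\nu\VV$ is Hodge. If $v\in O(\R)$ is Hodge at $s$, then $T=T_vO$ is a real Hodge substructure of the fibre. Let $e(O)$ be the maximum, over such pairs, of
\[ \dim T^{0,0}+2\min(\dim S,\dim T^{1,-1}). \]
Clearly $e(O)\le\dim O$. Let $r$ be the Witt index of $L_\Q$.

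\begin{thm}[\textbf{General Upper Bound}]\label{upper}
For every variation and every orbit $O$ as above,
\[ \deg\NL_{O,\nu}\ll\nu^{e(O)}(\log\nu)^r,\qquad \deg\HC_n\ll n^{(h^{0,0}-1)/2+\min(\dim S,\,h^{1,-1})}(\log n)^r. \]
\end{thm}

The first bound replaces the exponent $2\dim O$ of \cite[Cor. 1.25]{U1} by at most $\dim O$. The second has exponent at most $(m-1)/2$, against at least $m^2-2$ in \cite[Cor. 1.26]{U1}. These two bounds are not optimal in general, and we do not prove a matching lower bound for a general orbit.

\subsection{A Sketch of the Arguments}

Linear sections reduce the problem to counting isolated points of $\HC_n$. The main case is $F^2=0$, $\dim S=h$. Let $y$ denote the logarithm of the inverse distance to the boundary of $S$.

We first bound the number of lattice points near a definable set of real Hodge vectors whose normal spaces contain an $\ell$-dimensional subspace stable under the Weil operator. Such a subspace is non-degenerate for $Q$. This gives a saving of $n^{\ell/2}$ however distorted the Hodge metric is. Taking $\ell=3$ disposes of excess components and of nearly tangential intersections.

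In the region $y\ll\sqrt n$ we replace the count by the integral of a Thom form. This leads to smoothly weighted counts of points on a quadric, which we evaluate with relative error $yn^{-1/2+\ep}$. In the region $y\gg\sqrt n$ we move each Hodge vector by $\sqrt n$ powers of the local monodromy, and show that the resulting vectors are essentially distinct.

\subsection{Comparison with Other Work}

For projective $S$ and $F^2=0$, the theta series of Kudla and Millson \cite{KM} give the virtual degree with error $O(n^{m/4})$. Summing Thom forms over the lattice is their idea. For variations of K3 type over quasi-projective curves, Tayou \cite{Ta} proved the asymptotic formula with multiplicities, and Garc\'ia \cite{Ga} computed the boundary corrections to modularity. Tayou and Tholozan \cite{TT} proved equidistribution on relatively compact subsets in any dimension, identified the limit as $c_h(F^1)$, and conjectured that their estimates hold globally. What we add is an error term, with the optimal exponent, for a single $n$ and a non-compact base of any dimension.

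The reduction to Siegel sets comes from \cite{U1}, and Lemma \ref{size} is a variant of \cite[Prop. 3.3]{U1}. Estimating near-critical values by integration along paths goes back to Yomdin \cite{Yo}. Atypical Hodge points are counted by means of the Pila-Wilkie theorem in \cite{U2}; we use the same tool in \S\ref{reducedsec}. The positivity of $\kappa$ rests on \cite{KU}. The auxiliary family in the proof of Theorem \ref{jacobians} is that of Greer and Lian \cite{GL}, and the arithmetic factor in that theorem also occurs in \cite{IL}.

\section{Recollections on Period Maps}

Throughout we abbreviate $\Err=n^{(m-3)/2+\ep}$.

\subsection{Linear Sections}\label{slices}

Write $I_n(S)$ for the number of isolated points of $\HC_n$. Let $S_j$ be a very general linear section of $S$ of dimension $j$. By Bertini's theorem, $I_n(S_j)$ is the total degree of the components of $\HC_n$ of dimension $\dim S-j$, for all $n$ at once. The same applies to $Z_n$, $Z'_n$ and $\NL_{O,\nu}$. For $j\ge1$ the section is smooth and connected, and has the same monodromy group as $S$ by the Lefschetz theorem. Being Hodge imposes $h$ equations, so
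\begin{equation}\label{slice}
\deg\HC_n=\sum_{j\le\min(h,\dim S)}I_n(S_j).
\end{equation}

In estimating $I_n(S)$ we may pass to a finite \'etale cover. We therefore assume that $S$ is the complement of a simple normal crossing divisor in a smooth projective variety, and that the local monodromy is unipotent.

\subsection{Sectors and Siegel Sets}

Cover the compactification by finitely many polydiscs which meet $S$ in $(\Delta^*)^k\times\Delta^{\dim S-k}$, and uniformize the punctured factors by $e^{2\pi iz_j}$, with $z_j=x_j+iy_j$. We can arrange that $S$ is covered by the sets
\[ \widehat\Sigma=\{(z,\zeta):0\le x_j\le1,\ y_j\ge1,\ |\zeta_j|\le1/2\}. \]
Put $y=y(s)=\max(1,y_1,\dots,y_k)$. The period map lifts to a map $\psi$ to the period domain $D$ of $(L,Q)$, and $z_j\mapsto z_j+1$ acts on it by $e^{N_j}$.

Let $V=L_\R$, and let $V_s\subset V$ be the space of real Hodge vectors at $s$. We write $C_s$ for the Weil operator, $|\cdot|_s$ for the Hodge norm and $\theta$ for the Higgs field. The symbol $\|\cdot\|$ denotes a fixed Euclidean norm, either on $V$ or in the coordinates $(z,\zeta)$. By Griffiths transversality, every $C^1$ path $(s,v)$ with $v\in V_s$ satisfies
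\begin{equation}\label{path}
\dot v\in H_s^{1,-1}\oplus H_s^{0,0}\oplus H_s^{-1,1},\qquad \dot v^{-1,1}=\theta(\dot s)v .
\end{equation}

A \emph{Witt basis} is a basis $f_1,\dots,f_m$ of $L_\Q$ with $Q(f_i,f_j)=0$ unless $j=i^*$. Here the involution $i\mapsto i^*$ exchanges $i$ and $m+1-i$ for $i\le r$, and fixes the remaining \emph{middle} indices. We require $Q(f_i,f_{i^*})=1$ for $i\le r$, and $Q(f_i)\in\Z$. Let $C_0$ exchange $f_i$ and $f_{i^*}$ for $i\le r$, and multiply each middle $f_i$ by the sign of $Q(f_i)$.

Let $B$ be the largest integer with $F^B\neq0$. We use the following known facts.

\begin{itemize}
\item[(P1)] The map $\psi$ is Lipschitz from the Poincar\'e metric to an invariant metric on $D$. On $\widehat\Sigma$ the Hodge norm of $N_j$ is $O(1/y_j)$. See \cite{Sc,CKS}.
\item[(P2)] On $\widehat\Sigma$ we have $y^{-B}\|v\|\ll|v|_s\ll y^B\|v\|$. This follows from the norm estimates \cite[Thm. 5.21]{CKS}, since all weights of the monodromy weight filtrations lie in $[-2B,2B]$.
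\item[(P3)] If $y(s)=y_j$ and $v\in V_s$, then $|\theta(\partial/\partial x_j)v-(N_jv)^{-1,1}|_s\ll e^{-y}|v|_s$. Indeed, by the nilpotent orbit theorem \cite{Sc}, $\exp(-\sum z_iN_i)\psi$ extends holomorphically to the polydisc. Its $z_j$-derivative is therefore $O(e^{-2\pi y_j})$, and the changes of norm cost only a power of $y$.
\item[(P4)] The map $\psi$ is definable near $\widehat\Sigma$, and $\psi(\widehat\Sigma)$ lies in finitely many Siegel sets \cite[Thm. 1.5]{BKT}. These may be taken for the orthogonal group \cite{Or}.
\end{itemize}

Concretely, (P4) divides $\widehat\Sigma$ into finitely many definable \emph{sectors} $\Sigma$, each with a Witt basis, such that for $s\in\Sigma$
\[ C_s=g_sC_0g_s^{-1},\qquad g_s=\gamma\Lambda^{-1},\qquad\Lambda=\operatorname{diag}(\lambda_1,\dots,\lambda_m). \]
Here $\lambda_i\lambda_{i^*}=1$ and $0<\lambda_1\le\dots\le\lambda_r\le1$, while $\gamma$ lies in a fixed compact subset of the stabilizer in $\Orth(V)$ of the flag $(\langle f_1,\dots,f_i\rangle)_{i\le r}$. We choose $\gamma$ and $\Lambda$ definably in $s$. The element $\Lambda\gamma^{-1}\Lambda^{-1}$ stays in a compact set, so in the Witt basis
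\begin{equation}\label{norm}
|v|_s^2\asymp\sum_i\lambda_i^2v_i^2 .
\end{equation}

By definability, a single vector of $L$ accounts for $O(1)$ isolated points of $\HC_n$ over each sector. For upper bounds it thus suffices to count vectors.

We also use the following consequence of cell decomposition. Each member of a definable family is a union of $O(1)$ cells, and any two points of a cell are joined in it by a \emph{tame path}. By this we mean a path made of $O(1)$ pieces, on each of which every coordinate is $C^1$ and monotone.

\section{Hodge Vectors in Siegel Sets}

Fix a sector $\Sigma$, and put $\eta(s)=(ny(s))^{-5B-2}$.

\subsection{The Size of a Hodge Vector}

\begin{lem}\label{size}
Let $s\in\Sigma$ and $u\in L$, with $|u|_s\ll\sqrt n$ and $\|C_su-u\|\le1$. Then $\|u\|\ll n$. If $u$ is orthogonal to $f_1,\dots,f_r$, then $\|u\|\ll\sqrt n$.
\end{lem}

\begin{proof}
Suppose that $u$ is orthogonal to $f_1,\dots,f_j$, where $0\le j\le r$. Then so is $u'=\gamma^{-1}u$, that is, $u'_{i^*}=0$ for $i\le j$. The first $j$ coordinates of $\gamma^{-1}C_su=\Lambda^{-1}C_0\Lambda u'$ therefore vanish, and $|u'_i|\ll1$ for $i\le j$. For all $i$ we have $|u'_i|\ll\sqrt n/\lambda_i$. Taking $j=r$ gives the second claim.

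The numbers $Q(u,f_i)\ll\lambda_i\sqrt n$ have bounded denominators, so they vanish when $\lambda_i<cn^{-1/2}$, for a small constant $c$. Taking for $j$ the number of such indices gives the first claim.
\end{proof}

\subsection{Point Counting Upper Bounds}

\begin{prop}\label{key}
Let $\mathcal P$ be a set of pairs $(s,v)$ with $s\in\Sigma$, $v\in V_s$ and $Q(v)=n$. Suppose that each pair is assigned a $C_s$-stable subspace $\Pi\subset V$ of dimension $\ell$, such that every $C^1$ path in $\mathcal P$ satisfies
\[ |\pr_\Pi\dot v|_s\le2\eta(s)\|\dot s\|, \]
where $\pr_\Pi$ is the orthogonal projection. Suppose also that $(\mathcal P,\Pi)$ belongs to a fixed definable family. Then
\[ \#\{u\in L:|u-v|_s\le\eta(s)\text{ for some }(s,v)\in\mathcal P\}\ll n^{(m-\ell)/2}(\log n)^r . \]
\end{prop}

\begin{proof}
For $i\le r$ let $\tilde\lambda_i$ be $\max(\lambda_i,n^{-1/2})$ rounded up to a power of $2$, and extend by $\tilde\lambda_i\tilde\lambda_{i^*}=1$. There are $O((\log n)^r)$ possibilities for $\tilde\lambda$. By (\ref{norm}), (P2) and Lemma \ref{size}, the vectors to be counted satisfy
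\[ |u_i|\ll\sqrt n/\tilde\lambda_i, \]
and each of these bounds is $\gg1$.

\medskip\noindent\textbf{Choice of coordinates.} The basis $b_i=f_i/\lambda_i$ has constant Gram matrix for $Q$, and is uniformly equivalent to a Hodge-orthonormal basis. Let $\xi$ be a unit vector spanning $\bigwedge^\ell\Pi$. Since $\Pi$ is $C_s$-stable,
\[ \pm1=Q(\xi,\xi)=\sum_{|J|=\ell}c_J\,Q(\xi,b_J)\,Q(\xi,b_{J^*}), \]
where $b_J=\bigwedge_{i\in J}b_i$ and the $c_J$ are constants. All factors are bounded. So for some $J$ both $|Q(\xi,b_J)|$ and $|Q(\xi,b_{J^*})|$ are $\gg1$. Exchanging $J$ and $J^*$ if necessary, we obtain
\begin{equation}\label{J}
\prod_{i\in J}\tilde\lambda_i\le1,\qquad |x|_s\ll|\pr_\Pi x|_s\quad\text{for }x\in\langle f_i:i\in J\rangle .
\end{equation}
Partition $\mathcal P$ definably according to $(\tilde\lambda,J)$, and fix one part. The number of possible values of $(u_i)_{i\notin J}$ is
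\[ \ll\prod_{i\notin J}\sqrt n/\tilde\lambda_i=n^{(m-\ell)/2}\prod_{i\in J}\tilde\lambda_i\le n^{(m-\ell)/2}. \]
It remains to show that each value occurs for $O(1)$ vectors $u$.

\medskip\noindent\textbf{The fibres.} Consider the triples $(s,v,\delta)$ such that $(s,v)$ is in our part, $|\delta|_s\le\eta(s)$, and the real vector $u=v+\delta$ has the prescribed coordinates outside $J$. These sets form a definable family. Along a tame path $\dot u$ lies in the span of the $f_i$ with $i\in J$. So (\ref{J}) and (P2) give
\[ \|\dot u\|\ll y^B|\pr_\Pi\dot u|_s\ll y^B\eta\|\dot s\|+y^{2B}\|\dot\delta\| . \]
The first term is at most $n^{-2}y^{-2}\|\dot s\|$. Its integral is $O(n^{-2})$, because the only unbounded coordinates of $s$ are the $y_j\le y$. Next, $\|\delta\|\ll n^{-2}y^{-4B}$. Hence $y^{2B}|\dot\delta_i|\ll|\delta_i|^{-1/2}|\dot\delta_i|$ wherever $\delta_i\ne0$, and the second term has integral $O(n^{-1})$. Thus $u$ varies by $O(n^{-1})$ on each cell, and each cell contributes at most one lattice vector.
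\end{proof}

For the rest of this section assume that $F^2=0$, $\dim S=h$ and $m\ge6$. Then $\eta=(ny)^{-7}$. For $v\in V_s$, let $\mu(s,v)$ be the least singular value of the complex linear map $\theta(\cdot)v:T_sS\to H_s^{-1,1}$, for the norms $\|\cdot\|$ and $|\cdot|_s$.

\begin{defn}
A vector $u\in L$ is \emph{exceptional} for $\Sigma$ if there are $s\in\Sigma$ and $v\in V_s$ with $Q(v)=n$, $|u-v|_s\le\eta(s)$ and $\mu(s,v)\le\eta(s)$.
\end{defn}

\begin{cor}\label{exceptional}
There are $O(\Err)$ exceptional vectors.
\end{cor}

\begin{proof}
If $\mu(s,v)\le\eta$, choose definably a unit vector $\phi\in H_s^{-1,1}$ whose Hodge inner product with $\theta(\dot s)v$ has size at most $\eta\|\dot s\|$ for all $\dot s$. By (\ref{path}) and $Q(v,\dot v)=0$, Proposition \ref{key} applies with $\Pi=\langle v,\operatorname{Re}\phi,\operatorname{Im}\phi\rangle$ and $\ell=3$.
\end{proof}

\subsection{Hodge Vectors near the Boundary}

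\begin{prop}\label{deep}
Fix $c>0$. There are $O(\Err)$ vectors $u\in L$ with $Q(u)=n$ which are Hodge at some $s\in\Sigma$ with $y(s)\ge c\sqrt n$.
\end{prop}

Here and below we use the divisor bound: a fixed non-degenerate binary form takes a given non-zero value $O(n^\ep)$ times in a box of size $n^{O(1)}$.

\begin{proof}
We may assume that $y(s)=y_1$ and that $u$ is not exceptional. Put $N=N_1$ and $W=\langle f_1,\dots,f_r\rangle$. By Meyer's theorem $r\ge1$.

If $u\in W^\perp$, then $\|u\|\ll\sqrt n$ by Lemma \ref{size}, and the middle coordinates of $u$ represent $n$. There are $O(n^{(m-r-2)/2+\ep})$ such vectors if $m-2r\ge2$, and $O(n^{(m-1)/4})$ otherwise. Both bounds are $O(\Err)$, so assume $u\notin W^\perp$.

Consider the lattice vectors $w=e^{-kN}u$ for integers $0\le k\le\sqrt n$. They depend polynomially on $k$, so all but $O(1)$ of them lie outside $W^\perp$. By (P1) we have $|w|_s\ll\sqrt n$. By Lemma \ref{size}, (P1) and (P2),
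\[ \|w\|\ll n+\sum_{1\le j<m}k^j\,y\,|N^ju|_s\ll n+\sum_{1\le j<m}n^{(j+1)/2}y^{1-j}\ll n . \]
Thus $w$ lies in the set $\mathcal A$ of lattice vectors outside $W^\perp$ with
\[ Q(w)=n,\qquad |w_i|\ll n,\quad |w_iw_{i^*}|\ll n\quad(\text{all }i),\qquad|w_i|\ll\sqrt n\quad(i>r). \]

We claim that $\#\mathcal A\ll n^{m/2-1+\ep}$. For $i\le r$ the pair $(w_i,w_{i^*})$ has $O(n\log n)$ possible values. If one such pair has non-zero product, the other coordinates leave $O(n^\ep)$ values for it, as required. Otherwise the middle coordinates represent $n$, so one of them is determined up to sign by the rest. Moreover some pair has $w_{i^*}\neq0$ and $w_i=0$, and so has only $O(\sqrt n)$ values. This proves the claim.

It now suffices to show that each $w\in\mathcal A$ arises from $O(1)$ pairs $(u,k)$. Consider the definable set of $(\tau,s)\in\R\times\Sigma$ such that
\[ y(s)=y_1\ge c\sqrt n,\qquad v=e^{\tau N}w\in V_s,\qquad\mu(s,v)>\eta(s). \]
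Along a path in this set $\dot v=\dot\tau Nv$. By (\ref{path}) and (P3),
\[ |\theta(\dot s-\dot\tau\,\partial/\partial x_1)v|_s\ll\sqrt n\,e^{-y}|\dot\tau| . \]
For large $n$ this forces $\|\dot s-\dot\tau\,\partial/\partial x_1\|\le|\dot\tau|/2$, and hence $|\dot\tau|\le2|\dot x_1|$. Since $0\le x_1\le1$, the coordinate $\tau$ varies by $O(1)$ along a tame path. It therefore takes $O(1)$ integer values on the whole set.
\end{proof}

\section{Analytic Tools}

In this section $F^2=0$, $\dim S=h$ and $m\ge6$.

\subsection{Smooth Point Counting}

Let $dv$ give $L$ covolume one, and let $d\mathrm m=dv/dQ$ be the induced measure on $\{Q=1\}$. We write $e(x)=e^{2\pi ix}$ and $\mathbb E$ for the mean of a periodic function. A quantity is \emph{negligible} if it is $O(n^{-A})$ for every $A$.

If $x_0\in\Q$ has denominator $q$, a Gauss sum $\mathbb E\,e(x_0Q_0(w)+\text{linear})$ for a fixed non-degenerate form $Q_0$ of rank $m_0$ is $O(q^{-m_0/2})$. In particular the standard expansion
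\begin{equation}\label{series}
\Sing(n)=\sum_{x_0\in\Q/\Z}\mathbb E_{v\in L}\,e(x_0(Q(v)-n))
\end{equation}
converges absolutely, and $\Sing(n)\ll1$.

\begin{prop}\label{smooth}
Let $\Phi$ range over a bounded subset of $C_c^\infty(V)$. For $s\in\Sigma$ with $y=y(s)\ll\sqrt n$,
\[ \sum_{v\in L,\ Q(v)=n}\Phi(g_s^{-1}v/\sqrt n)=\Sing(n)\,n^{m/2-1}\int\Phi\,d\mathrm m+O(y\Err). \]
\end{prop}

\begin{proof}
Absorbing $\Lambda\gamma^{-1}\Lambda^{-1}$ into $\Phi$, we may replace $g_s^{-1}$ by $\Lambda$. Put $R_i=\lambda_i\sqrt n$. Applying (P2) to $\VV$ and to $\bigwedge^r\VV$ gives
\begin{equation}\label{lambda}
R_1\gg\sqrt n/y\gg1,\qquad\lambda_1\cdots\lambda_r\gg y^{-h}.
\end{equation}
In particular an error $n^{m/2-1+\ep}/R_1$ is acceptable. We detect the equation by $\int_0^1e(x(Q(v)-n))\,dx$. Fix a small $\delta>0$. Say that there is a \emph{gap} at $k\le r$ if $\lambda_k\le n^{-2\delta}\lambda_{k+1}$, where for $k=r$ we read $\lambda_{k+1}$ as $1$.

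\medskip\noindent\textbf{No gap.} Here $\lambda_1\ge n^{-2r\delta}$, and the classical circle method applies. In the Farey dissection of order $\sqrt n$ write $x=x_0+\beta$, with $x_0$ of denominator $q$, and put $R=q(1+n|\beta|)\ll\sqrt n$. Poisson summation modulo $q$ expresses $\sum_v\Phi(\Lambda v/\sqrt n)e(xQ(v))$ as a sum over $l\in L^\vee$ of a Gauss sum times
\[ n^{m/2}\int\Phi(v)\,e\big(n\beta Q(v)-\sqrt n\,l(\Lambda^{-1}v)/q\big)\,dv\ll n^{m/2}(1+n|\beta|)^{-m/2}. \]
Each term is thus $O(n^{m/2}R^{-m/2})$. By integration by parts, only $\|l\|\le n^{O(\delta)}R/\sqrt n$ matters. So non-zero $l$ occur only when $R\ge n^{1/2-O(\delta)}$, and they contribute $O(n^{m/4+O(\delta)})$.

The terms $l=0$, extended to all $x_0\in\Q/\Z$ and $\beta\in\R$, give the main term. The extension adds only pairs with $R\gg\sqrt n$. The pairs with $R\le R'$ have total measure $O(R'^2/n)$, so it costs $O(n^{m/4})$. This settles the case, as $m/4\le(m-3)/2$.

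\medskip\noindent\textbf{A gap at $k$.} Multiplying $L$ by a constant and $n$ by its square does not change the statement, so assume $L\subset\bigoplus\Z f_i$. We sum separately over each coset $(b_0,w_0,a_0)+M\Z^m$ in $L$, for a fixed $M$. Here $v=(b,w,a)$, with $b_i=v_i$ and $a_i=v_{i^*}$ for $i\le k$. Then
\[ Q(v)=2a\cdot b+Q_0(w),\qquad|a_i|\ll R_i,\qquad|b_i|\ll n/R_i, \]
where $Q_0$ has rank $m_0=m-2k$.

\medskip\noindent\emph{Step 1: the terms $a=0$.} Delete the first $j$ hyperbolic planes from $Q$, and let $T_j$ count the representations of $n$ by the remaining form with $|v_i|\ll\sqrt n/\lambda_i$. Separating the cases where the next hyperbolic plane takes a non-zero or a zero value gives
\[ T_j\ll n^{m/2-j-1+\ep}+(n/R_{j+1})T_{j+1}\qquad(j<r). \]
Also $T_r\ll n^{m/2-r-1+\ep}$, unless $L$ has signature $(r+1,r)$, in which case $T_r\le2$. The terms $a=0$ contribute $\ll T_k\prod_{i\le k}n/R_i$. This is $O(n^{m/2-1+\ep}/R_1)$, plus $O(\prod_{i\le r}n/R_i)$ in signature $(r+1,r)$. In that signature $r=2h$ and $m=4h+1$, and (\ref{lambda}) bounds the extra term by $n^hy^h\ll yn^{2h-1}\le y\Err$.

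\medskip\noindent\emph{Step 2: a fixed $a\ne0$.} Apply Poisson summation in $b$. Apart from a negligible error, only the frequencies $l/M$ with $l\in\Z^k$ and
\[ |2xa_i-l_i/M|\le n^{\delta-1}R_i\qquad(i\le k) \]
contribute. For these $|a_jl_i-a_il_j|\ll n^\delta\lambda_k^2\le n^{-3\delta}$, so $l=2Mx_0a$ with $x_0\in\Q$. The denominator $q$ of $x_0$ divides $2Ma$. Using a non-zero coordinate of $a$, we see that $\beta=x-x_0$ satisfies $q(1+n|\beta|)\ll n^\delta R_k$.

As a function of $w$, the weight $\Phi(\Lambda v/\sqrt n)e(\beta Q_0(w))$ is smooth at the scale
\[ \lambda_{k+1}\sqrt n/(1+n|\beta|)\gg n^\delta q. \]
So in Poisson summation in $w$ modulo $qM$, the non-zero frequencies are negligible. We may then extend $\beta$ to $\R$ at negligible cost. The contribution of $a$ is therefore
\[ \frac{M^{k-m}\,n^{m/2-1}}{R_1\cdots R_k}\,H\Big(\frac{a_1}{R_1},\dots,\frac{a_k}{R_k}\Big)\sum_qA(q,a),\qquad A(q,a)=\sum_{x_0}\mathbb E_{b,w}\,e(x_0(Q(v)-n)). \]
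Here $x_0\in\Q/\Z$ runs over the elements of order $q$, and $H$ is the density of the push-forward of $\Phi\,db\,dw\,da/dQ$ from $\{Q=1\}$ under $v\mapsto a$. This map is a submersion, since no vector of the quadric lies in $\langle f_1,\dots,f_k\rangle$. Hence $H$ lies in a bounded subset of $C_c^\infty(\R^k)$.

\medskip\noindent\emph{Step 3: the sum over $a\neq0$.} The function $A(q,\cdot)$ has period $q$ and vanishes unless $q\mid2Ma$. Put $\iota=\min(k-1,1)$. We claim that
\[ A(q,a)\ll q^{\iota-1+\ep}\gcd(q,n). \]
The bound $q^{1-m_0/2}$ gives this if $k=1$, since then $m_0\ge4$, and also if $k\ge2$ and $m_0\ge2$. If $m_0\le1$, the sum over $x_0$ is a Ramanujan sum, so $A(q,a)\ll\mathbb E_w\gcd(q,Q_0(w)-n)$. This suffices, because for fixed $c\neq0$ the congruence $cw^2\equiv n\bmod d$ has $O(d^\ep\gcd(d,n))$ roots.

For each $q$, the support of $A(q,\cdot)$ consists of $O(1)$ classes modulo $qM$. On each class
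\[ \frac1{R_1\cdots R_k}\sum_{a\ne0}H\Big(\frac{a_1}{R_1},\dots,\frac{a_k}{R_k}\Big)=(qM)^{-k}\int H+O(q^{-\iota}/R_1). \]
For $q\le R_1$ this is the error in a Riemann sum. For $R_1<q\le CR_k$, the left side and the first term on the right are both $\ll\prod_i\max(1/R_i,1/q)\ll q^{-\iota}/R_1$. For $q>CR_k$, with $C$ a large constant, the sum is empty and the error is even $O(q^{-\iota-1})$.

By (\ref{series}), the first terms on the right add up, over all $q$ and all cosets, to the main term. The errors add up to $n^{m/2-1}$ times
\[ \ll\frac1{R_1}\sum_{q\le C\sqrt n}q^{\ep-1}\gcd(q,n)+\sum_{q>C\sqrt n}q^{\ep-2}\gcd(q,n)\ll\frac{n^{2\ep}}{R_1}.\qedhere \]
\end{proof}

\subsection{Thom Forms}

Let $E=V_\C/F^0$, a homogeneous Hermitian holomorphic bundle of rank $h$ on $D$. Its Chern connection determines a Thom form $U$ \cite{MQ}. This is a closed $\Orth(V)$-invariant $2h$-form on $E$ with fibre integral one, which we take to be supported in the unit disc bundle. Let $U'$ be its contraction with the radial vector field.

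A vector $v\in V$ with $Q(v)=n$ gives a holomorphic section $\sigma=v/\sqrt n\bmod F^0$. For $0<t\le1$ put $U_t=(\sigma/t)^*U$ and $U'_t=(\sigma/t)^*U'$. Then
\begin{equation}\label{transgression}
t\,\partial_tU_t=-dU'_t,
\end{equation}
and $|v|_s^2=n(1+4|\sigma|^2)\le5n$ on the supports of these forms. We measure forms on $S$ using a metric of Poincar\'e type.

For powers of two $Y_1,\dots,Y_k\ge1$, consider the box
\[ P_Y=\{0\le x_j\le Y_j\le y_j\le2Y_j,\ |\zeta_j|\le1/2\}. \]
In the coordinates $(z_j/Y_j,\zeta)$ it is a fixed compact set. By (P1) it is covered by $O(1)$ balls of fixed radius whose doubles map, after translation by $\Orth(V)$, into a fixed small ball of $D$ over which $E$ is trivial. If $|\sigma|\le1$ somewhere on $P_Y$, then $|v|_s\ll\sqrt n$ on all these balls. On each of them $\sigma$ is then a uniformly bounded holomorphic map $f$ to $\C^h$. We call this the \emph{local model}.

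\begin{lem}\label{mass}
We have $\int_{P_Y}(|U_t|+|U'_t|)\ll\log^h(2/t)$, uniformly in $v$ and $Y$.
\end{lem}

\begin{proof}
In the local model, with coordinate $z\in\C^h$, both forms are pull-backs of bounded forms by $z\mapsto(z,f(z)/t)$. They are therefore $\ll\det(1+t^{-2}df^*df)$, and they are supported where $|f|\ll t$. On that set the Levi form of
\[ \varphi=|z|^2+\log(t^2+|f|^2) \]
is $\gg1+t^{-2}df^*df$. The function $\varphi$ is plurisubharmonic and $|\varphi|\ll\log(2/t)$. The Chern-Levine-Nirenberg inequality \cite[III.3.3]{De} bounds the mass of $(dd^c\varphi)^h$ on the ball by $O(\sup|\varphi|^h)$, the supremum being taken over its double.
\end{proof}

Define invariant forms on $D$ by $\Omega_t=\int_{Q(x)=1}(\sigma_x/t)^*U\,d\mathrm m(x)$, where $\sigma_x=x\bmod F^0$. The following is a version of the computation of the pull-push form in \cite{TT}.

\begin{lem}\label{constant}
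We have $\int_S\Omega_1=\kappa$.
\end{lem}

\begin{proof}
By (\ref{transgression}), $\Omega_t-\Omega_1$ is the differential of an invariant form. Invariant forms are bounded on $S$, which is complete and of finite volume. So $\int_S\Omega_t$ does not depend on $t$.

Write $x=x^0+x^\perp$ in $V_s\oplus V_s^\perp$. The form $(\sigma_x/t)^*U$ is supported where $|x^\perp|_s\ll t$. Up to $O(t^{1-2h})$, it is an approximate identity in $x^\perp$ times the pull-back of the volume form of $E_s$ by $\theta(\cdot)x^0$. Hence $\Omega_t$ converges uniformly on $S$, as $t\to0$, to
\[ \Omega_0=|\det L|^{-1/2}\int_{x\in V_s,\ Q(x)=1}\ \bigwedge_{j=1}^hi\,\xi_j\wedge\overline{\xi_j}\ \frac{dx}{dQ},\qquad\xi_j=Q(x,\theta\phi_j). \]
Here $(\phi_j)$ is a unitary frame of $F^1$ and $dx$ is the Euclidean measure of $(V_s,Q)$. The integrand is homogeneous of degree $2h$ in $x$, so
\begin{equation}\label{gauss}
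\Omega_0=\frac{\pi^{m/2}}{\Gamma(m/2)|\det L|^{1/2}}\int_{V_s}e^{-\pi Q(x)}\bigwedge_{j=1}^hi\,\xi_j\wedge\overline{\xi_j}\ dx .
\end{equation}
We evaluate this by Wick's formula. The mean of $\xi_j\wedge\xi_l$ vanishes because $\theta\wedge\theta=0$. The mean of $i\,\xi_j\wedge\overline{\xi_l}$ is $\frac i{2\pi}Q(\theta\phi_j,\overline{\theta\phi_l})$, which by Griffiths' formula is $\frac{i}{2\pi}$ times the curvature matrix of $F^1$. The integral is the determinant of this matrix, namely $c_h(F^1)$.
\end{proof}

\begin{rem}\label{positive}
The identity between the Gaussian integral and $c_h(F^1)$ holds whatever the dimension of $S$, so $c_h(F^1)\ge0$. Suppose that the Hodge locus of some non-zero real vector $x$ has a local component of codimension $h$. On a transversal, $\sigma_x$ then has an isolated zero, which persists when $x$ is perturbed. By Sard's theorem it is non-degenerate for some nearby $x$. The integrand in (\ref{gauss}) is non-zero there, and so $\kappa>0$.
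\end{rem}

\section{Proofs of the General Theorems}

\subsection{Proof of Theorem \ref{upper}}

By \S\ref{slices} it suffices to count, on each sector of each $S_j$, the lattice vectors of $\nu O$ that are Hodge somewhere. Let $\mathcal P$ consist of the pairs $(s,v)$ with $v\in V_s\cap\nu O(\R)$, so that $n\asymp\nu^2$. By (\ref{path}), along a path in $\mathcal P$ the vector $\dot v$ lies in the real part of
\[ T^{0,0}\oplus K\oplus\overline K,\qquad K=T^{-1,1}\cap\theta(T_sS_j)v . \]
This space is $C_s$-stable and has dimension at most $e(O)$. Choose $\Pi$ definably in its orthogonal complement, $C_s$-stable and of dimension $m-e(O)$. Proposition \ref{key} gives the first bound.

The same argument, with the quadric $\{Q=n\}$ in place of $\nu O$, gives
\begin{equation}\label{codim}
I_n(S_j)\ll n^{(h^{0,0}-1)/2+\min(j,\,h^{1,-1})}(\log n)^r,
\end{equation}
and hence the second bound. \qed

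\subsection{Proof of Theorem \ref{main}}

The right side of (\ref{codim}) is $O(\Err)$ if $j<h$ or $F^2\neq0$. By (\ref{slice}) only $I_n(S_h)$ remains, with $F^2=0$. We show below that
\begin{equation}\label{goal}
I_n(S_h)=\kappa(S_h)\,\Sing(n)\,n^{m/2-1}+O(\Err).
\end{equation}
The left side is the same for all very general sections, and $\Sing$ has mean value one by (\ref{series}). So $\kappa(S_h)$ is the same for all of them, and Crofton's formula identifies it with (\ref{kappa}). It thus suffices to prove (\ref{goal}), and we write $S$ for $S_h$.

Choose a smooth function $\rho\ge1$ on $S$ which in each polydisc differs from $\sum y_j$ by a function smooth across the boundary. Then $\rho\asymp y$ and $|d\rho|\ll\rho$. Put $\chi=\chi_0(\rho/\sqrt n)$, where $\chi_0$ is a cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let $\mathcal W\to S$ be the covering space of pairs $(s,v)$ with $v\in\VV_s$ and $Q(v)=n$. Then $\HC_n$ is the zero set of $\sigma$ on $\mathcal W$. Set
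\[ J(t)=\int_{\mathcal W}\chi\,U_t,\qquad\tau=n^{-12},\qquad t_0=\tau^4 . \]
The integrand has compact support.

\medskip\noindent\textbf{Evaluating $J(1)$.} By (P1) and invariance, the density of $U_1$ at $(s,v)$ is $\Phi_s(g_s^{-1}v/\sqrt n)$, with $\Phi_s$ in a bounded subset of $C_c^\infty(V)$. Proposition \ref{smooth} gives
\[ \sum_vU_1=\Sing(n)\,n^{m/2-1}\,\Omega_1+O(y\Err) \]
on the support of $\chi$. Now $\int_S\chi y\ll\log n$, and $\{\rho\ge\sqrt n\}$ has volume $O(n^{-1/2})$. By Lemma \ref{constant},
\[ J(1)=\kappa\,\Sing(n)\,n^{m/2-1}+O(\Err). \]

\medskip\noindent\textbf{Shrinking the Thom form.} By (\ref{transgression}) and Stokes' theorem,
\[ |J(1)-J(t_0)|\ll\int_{t_0}^1\frac{dt}t\int_{\mathcal W}|d\chi|\,|U'_t| . \]
The support of $d\chi$ is covered by the sets $\widehat\Sigma\cap P_Y$ with $\max Y_j\asymp\sqrt n$. The box $P_Y$ consists of $Y_1\cdots Y_k$ integer translates of such a set, and monodromy permutes the vectors $v$. Hence
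\[ \sum_v\int_{\widehat\Sigma\cap P_Y}|U'_t|=\frac1{Y_1\cdots Y_k}\sum_v\int_{P_Y}|U'_t|\ll\frac{n^{m/2-1+\ep}}{Y_1\cdots Y_k}. \]
Here Lemma \ref{mass} bounds each term, and Proposition \ref{smooth} bounds the number of $v$ with $|v|_s\ll\sqrt n$. Summing over $Y$ gives $J(t_0)=J(1)+O(\Err)$.

\medskip\noindent\textbf{Relating $J(t_0)$ to the count.} We work over $\{\rho\le3\sqrt n\}$, where the injectivity radius is $\gg n^{-1/2}$. Let $\mu'$ be the least singular value of $\nabla\sigma$ for the Poincar\'e and Hodge metrics, and fix a large constant $C$.

Suppose first that $|\sigma|\le t_0$ and $\mu'\le C\tau$ at a point $(s,u)$. Let $v$ be the projection of $u$ to $V_s$, rescaled so that $Q(v)=n$. Then $|u-v|_s\ll\sqrt n\,t_0$. The derivative $\nabla\sigma$ is linear in the vector, and for $v$ it equals $-\theta(\cdot)v/\sqrt n$. The Poincar\'e norm is $\ll\|\cdot\|$, so $\mu(s,v)\ll\sqrt n\,\tau$. Since $\eta(s)\gg n^{-21/2}$, the vector $u$ is exceptional.

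Call a zero of $\sigma$ \emph{regular} if $\mu'\ge\tau$ there. Second derivatives are bounded in the local model. So within distance $c\tau$ of a regular zero, for a small constant $c$, the norm $|\sigma|$ is $\gg\tau$ times the distance to that zero. The balls of radius $\tau^2$ around the regular zeros are therefore disjoint, and $|\sigma|>t_0$ on their boundaries. Each zero has index $+1$, so $U_{t_0}$ has integral $1$ over each ball.

By the inverse function theorem, a point above the support of $\chi$ with $|\sigma|\le t_0$ and $\mu'>C\tau$ lies within $O(\tau^3)$ of a regular zero. Outside the balls, then, only exceptional vectors contribute to $J(t_0)$. There are $O((\log n)^h)$ boxes $P_Y$ to consider, so by Corollary \ref{exceptional} and Lemma \ref{mass} these vectors contribute $O(\Err)$. The balls centred in $\{\rho>\sqrt n/2\}$ contribute $O(\Err)$ by Proposition \ref{deep} and Lemma \ref{mass}. Therefore
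\[ J(t_0)=\#\{\text{regular zeros with }\rho\le\sqrt n/2\}+O(\Err). \]
Every other isolated zero has an exceptional vector or satisfies $\rho>\sqrt n/2$. By Corollary \ref{exceptional} and Proposition \ref{deep} there are $O(\Err)$ of these. This proves (\ref{goal}). \qed

\subsection{Proof of Theorem \ref{reduced}}\label{reducedsec}

If the period dimension is less than $h$, then $c_h(F^1)=0$. Suppose that it is at least $h$ and that $F^2=0$. The sub-domain of $D$ where a given positive vector is Hodge has codimension $h$, and the algebraic monodromy group $\SO(L_\Q)$ is simple. In this situation some real translate of the sub-domain meets the period image in a component of codimension exactly $h$, by \cite[\S4]{KU}. So $\kappa>0$ by Remark \ref{positive}.

For the formula, (\ref{codim}) again reduces us to counting isolated points when $F^2=0$ and $\dim S=h$. M\"obius inversion, with
\[ \Sing^*(n)=\sum_{k^2|n}\mu(k)k^{2-m}\Sing(n/k^2), \]
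gives the analogue of (\ref{goal}) for primitive vectors. If $\pm v$ are the only Hodge vectors of norm $n$ at $s$, then $s$ is isolated in $Z'_n$ exactly when $(s,v)$ is isolated in $\HC_n$, and likewise for $Z_n$ when $v$ is primitive. It therefore suffices to prove the following.

\begin{lem}
There are $O(\Err)$ vectors $v\in L$ with $Q(v)=n$ such that, at some $s\in\Sigma$, both $v$ and a lattice vector $v'\ne\pm v$ of norm $n$ are Hodge.
\end{lem}

\begin{proof}
We may assume that $v$ is not exceptional. Consider the definable set of triples $(v,v',s)$ such that $v,v'\in V_s$ are linearly independent and $\theta(\cdot)v$ is invertible. It has finite fibres over $(v,v')$, so it is a finite union of graphs of continuous definable maps $s:\mathcal B\to\Sigma$. By the implicit function theorem, each such map is locally the restriction of a holomorphic map $s(v)$, defined for complex $v$ by the condition $v\in F^0_{s(v)}$.

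By Lemma \ref{size} our pairs $(v,v')$ have height $O(n)$. The block form of the Pila-Wilkie theorem \cite[\S3]{Pi}, \cite[\S8]{BD} covers the integral points of $\mathcal B$ of this height by $O(n^\ep)$ sets $\mathcal K\subset\mathcal B$. These come from finitely many definable families, and each is an open subset of a semialgebraic set.

We claim that $s(\mathcal K)$ has real dimension at most $2h-2$. Otherwise $s$ has rank at least $2h-1$ at a point of some Nash manifold in $\mathcal K$. The image of the tangent space there spans $T_sS$ over $\C$. So there is an $h$-dimensional Nash submanifold whose tangent space also has this property. Its complexification $\mathcal C$ is a germ of an $h$-dimensional algebraic variety, and $s$ maps $\mathcal C$ onto an open set. By analytic continuation, $v$ and $v'$ are orthogonal to $F^1_{s(v)}$ for all $(v,v')\in\mathcal C$, and they span a non-degenerate plane.

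The isotropic $h$-planes orthogonal to a non-degenerate plane have codimension $2h$ in the compact dual of $D$. An open piece of the period image thus lies in an algebraic subvariety of codimension at least $h$. But the Zariski closure of the period image is invariant under monodromy, and so is the whole compact dual. This proves the claim.

Decompose $s(\mathcal K)$ into $O(1)$ cells of class $C^1$, and let $\mathcal P$ consist of all pairs $(s,v)$ with $s$ in one cell, $v\in V_s$ and $Q(v)=n$. By (\ref{path}), along paths in $\mathcal P$ the vector $\dot v$ is orthogonal to $v$ and to a plane in $V_s^\perp$ depending only on $(s,v)$. Since $C_s=-1$ on $V_s^\perp$, Proposition \ref{key} applies with $\ell=3$.
\end{proof}

\subsection{Proof of Proposition \ref{sharp}}

Let $X$ be the modular curve of level three. It carries a variation $\VV_0$ whose fibre is the lattice of binary forms $ax^2+bxy+cy^2$, with $Q=4ac-b^2$. A form is Hodge at its root in the upper half plane. So the number of Hodge classes of norm $n$ is a constant multiple of the Hurwitz class number $H(n)$. Summing the mean value formula of \cite{CI} over imprimitive forms gives
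\[ \sum_{1\le n\le T}H(n)=\frac\pi{18}T^{3/2}-\frac T4+o(T). \]
Hence, as $t\to0^+$,
\[ f(t)=\sum_{n\ge1}\deg\HC_n(\VV_0)\,e^{-nt}=c_1t^{-3/2}\big(1-c_2\sqrt t+o(\sqrt t)\big),\qquad c_1,c_2>0 . \]

On $S=X^h$, with a Segre embedding, let $\VV$ be the orthogonal sum of the $h$ pull-backs of $\VV_0$ and the constant lattice $\Z^{m-3h}$ of type $(0,0)$. Each component of $\HC_n$ is a product of points and copies of $X$. Therefore
\begin{align*}
\sum_n\deg\HC_n\,e^{-nt}&=\Big(\sum_{k\in\Z}e^{-k^2t}\Big)^{m-3h}\big(f^h+O(f^{h-1})\big)\\
&=c_3t^{-m/2}\big(1-hc_2\sqrt t+o(\sqrt t)\big).
\end{align*}
On the other hand, (\ref{series}) gives $\sum_{n\le T}\Sing(n)=T+O(\sum_qq^{1-m/2}\log 2q)=T+O(1)$. It follows that
\[ \sum_n\Sing(n)n^{m/2-1}e^{-nt}=\Gamma(m/2)\,t^{-m/2}(1+O(t)). \]
An error $o(n^{(m-3)/2})$ would contribute only $o(t^{-(m-1)/2})$, which contradicts $c_2>0$. \qed

\section{Applications}

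\subsection{The Noether-Lefschetz Locus}

We prove Theorem \ref{surfaces}. The monodromy group has finite index in $\Orth(L)$ \cite{Be}. By the infinitesimal Torelli theorem the period dimension is $\binom{d+3}3-16$, which is at least $h=\binom{d-1}3$. Theorem \ref{reduced} therefore applies with $c_d=\kappa/2>0$. Since $u$ is square-free, $\NL_{\nu,u}=Z'_{u\nu^2}$. This gives both formulas.

The canonical class is a multiple of the hyperplane class, so $L$ is even by Wu's formula. It is indefinite, with cyclic discriminant group of order $d$. It therefore splits off a hyperbolic plane \cite[Cor. 1.13.5]{Ni}, say $Q=2ab+Q_0$. For even $n$, the solutions in which $a$ is a $p$-adic unit show that each Euler factor of $\Sing^*(n)$ is at least $1-1/p$. These factors are also $1+O(p^{1-m/2})$. Hence $1\ll\Sing^*(n)\le\Sing(n)\ll1$. \qed

\subsection{Splittings of Jacobians}

We prove Theorem \ref{jacobians}. An elliptic curve in the Jacobian of $C$ gives a splitting $H^0(K_C)=\C\alpha\oplus H$. The locus along which it persists is cut out by $g-1$ equations, whose differentials span $\alpha H\subset H^0(2K_C)$. Multiplication by $\alpha$ is injective, so this branch is smooth of codimension $g-1$.

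Distinct elliptic curves give distinct branches. To see this, suppose that $\alpha H=\alpha'H'$, and let $A$ be the divisor of zeros of the non-constant function $\alpha'/\alpha$. Every form in $H$ vanishes on $A$, so $h^0(A)\ge\deg A$ by Riemann-Roch. By Clifford's theorem $\deg A=2$, and $C$ is hyperelliptic. But no branch lies in the hyperelliptic locus. Indeed, for $g\ge3$ the conormal space of that locus is non-zero and anti-invariant under the hyperelliptic involution, whereas $\alpha H$ is invariant.

Thus $\deg\Ell_n$ is the number of pairs $(C,B)$ with $B\cdot\Theta=n$ and $C$ in a very general linear section $S_{g-1}$. On $X\times S_{g-1}$, with $X$ the modular curve of level three, consider
\[ \VV=\operatorname{Hom}(H_1(E),H_1(J(C))),\qquad Q(f)=\operatorname{tr}(f^\dagger f). \]
Here $F^2=0$, $h=g$ and $m=4g$. The lattice is a sum of $2g$ hyperbolic planes, so $\Sing(2n)n^{2g-1}$ is a constant multiple of the divisor sum $\sigma_{2g-1}(n)$.

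The Hodge vectors of norm $2n$ are the homomorphisms $f:E\to J(C)$ with $\deg f^*\Theta=n$. They are all isolated points of $\HC_{2n}$, so $\kappa>0$ by Remark \ref{positive}. Each is an isogeny of degree $n/e$ onto an elliptic curve $B$ with $B\cdot\Theta=e$, and $B$ receives $\sigma_1(n/e)$ such isogenies. Theorem \ref{main} gives
\[ \sum_{e|n}\sigma_1(n/e)\deg\Ell_e=c\,\sigma_{2g-1}(n)+O(n^{2g-3/2+\ep}),\qquad c>0 . \]
The Dirichlet inverse of $\sigma_1$ is $O(n^{1+\ep})$, and its convolution with $\sigma_{2g-1}$ is $n^{2g-1}\prod_{p|n}(1-p^{2-2g})$. The theorem follows. \qed

\end{document}
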